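\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sh}{sh}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\mathcal{G}}
\newcommand{\ol}{\overline}

\begin{document}
\title{Asymptotic enumeration of finite permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give asymptotic formulae, with exponentially small relative error, for the number of subgroups of $\Sym(n)$ and for the number of their conjugacy classes. We also determine the structure of a random subgroup, and prove a central limit theorem for the logarithm of its order. In particular, Kantor's conjecture that a random subgroup is nilpotent holds for even $n$, while for odd $n$ the probability of nilpotency tends to $0$. These results answer questions of Erd\H{o}s and Tur\'an, and of Roney-Dougal and Tracey.
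\end{abstract}

\section{Introduction}
Two basic problems in the asymptotic theory of permutation groups are to count the groups of degree $n$, and to describe a typical one. In this paper we solve both problems for large $n$.

Let $\sigma(n)$ be the number of subgroups of $\Sym(n)$, and let $\widetilde\sigma(n)$ be the number of their conjugacy classes. P. Erd\H{o}s and P. Tur\'an asked for an asymptotic formula for $\sigma(n)$, and for a statistical theorem on the orders of the subgroups (see \cite[Problem 1162]{Bloom}). L. Pyber \cite{PybAnnals} proved that $\log\sigma(n)$ has order of magnitude $n^2$, and conjectured that $\sigma(n)=2^{n^2/16+o(n^2)}$ (all logarithms are to the base $2$). By an argument of J.-C. Schlage-Puchta, the bounds of G. Tracey \cite{Tracey} on generator numbers of transitive groups reduce this conjecture to groups with bounded orbits. The conjecture was then proved by C. Roney-Dougal and Tracey \cite{RDT}, who obtained
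$$2^{n^2/16+\alpha n\log n}\le \sigma(n)\le 2^{n^2/16+\beta n^{3/2}}$$
for some positive constants $\alpha$ and $\beta$. As far as we know, these are the best bounds to date.

Throughout, put $h:=\lfloor n/2\rfloor$ and $\eps:=n-2h\in\{0,1\}$. Write $\Gal_h$ for the number of subspaces of $\F_2^h$, and $[y^h]$ for the coefficient of $y^h$. Our main result is the following.

\begin{Theorem}\label{Main} There is an absolute constant $\delta>0$ such that
\begin{align*}
\sigma(n)&=\bigl(1+O(2^{-\delta n})\bigr)\,n!\;\Gal_h\,[y^h]\Bigl(1+\frac y6\Bigr)^{\eps}\exp\Bigl(\frac y2+\frac{y^2}{6}+\frac{y^4}{384}\Bigr),\\
\widetilde\sigma(n)&=\bigl(1+O(2^{-\delta n})\bigr)\,\Gal_h\,[y^h](1+y)^{\eps}\exp\Bigl(y+\frac{7y^2}{6}+\frac{y^4}{12}\Bigr).
\end{align*}
\end{Theorem}

To put this in closed form, set $\theta_h:=\prod_{i\ge1}(1-2^{-i})^{-1}\sum_{k\in\mathbb Z}2^{-(k-h/2)^2}$. This number depends only on the parity of $h$, and is $7.3719\hdots$ in both cases.

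\begin{Corollary}\label{Closed} As $n\to\infty$,
\begin{align*}
\sigma(n)&\sim\frac{\theta_h\,2^{h^2/4}}{\sqrt2}\Bigl(\frac{(48n)^{3/8}}{6}\Bigr)^{\eps}\Bigl(\frac{n^7}{48e^7}\Bigr)^{n/8}\exp\Bigl(2\sqrt{\frac n3}+(3n)^{1/4}-\frac43\Bigr),\\
\widetilde\sigma(n)&\sim\frac{\theta_h\,2^{h^2/4}}{\sqrt{4\pi n}}\Bigl(\frac{3n}{2}\Bigr)^{3\eps/8}\Bigl(\frac{2e}{3n}\Bigr)^{n/8}\exp\Bigl(\frac76\sqrt{\frac{3n}2}+\Bigl(\frac{3n}2\Bigr)^{1/4}-\frac{49}{24}\Bigr).
\end{align*}
\end{Corollary}

The main terms count an explicit family of groups. Let $V_4$ and $D_8$ be the Klein group and the dihedral group of order $8$, acting transitively on $4$ points. Let $E$ be the extraspecial group $D_8\circ D_8$, acting transitively on $8$ points.

\begin{Definition} A subgroup $H$ of $\Sym(n)$ is \emph{standard} if
\begin{enumerate}[(a)]
\item each transitive constituent of $H$ is permutation isomorphic to one of $1$, $C_2$, $\Sym(3)$, $V_4$, $D_8$, $E$, of degrees $1,2,3,4,4,8$ respectively;
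\item at most one $H$-orbit has odd length; and
\item $H$ contains the derived subgroup of the direct product of its transitive constituents.
\end{enumerate}
\end{Definition}

\begin{Theorem}\label{Structure} There is an absolute constant $\delta>0$ such that the proportion of subgroups of $\Sym(n)$ which are not standard is $O(2^{-\delta n})$. The same holds for conjugacy classes of subgroups.
\end{Theorem}

W. Kantor \cite{Kantor} conjectured that a random subgroup of $\Sym(n)$ is nilpotent. This was disproved in \cite{RDT}, where the probability of nilpotency is shown to be bounded away from $1$ for $n\equiv3\pmod 4$. We can now determine this probability asymptotically.

\begin{Corollary}\label{KantorCor} Let $H$ be a uniformly random subgroup of $\Sym(n)$.
\begin{enumerate}[(i)]
\item If $n$ is even, then with probability $1-O(2^{-\delta n})$ the group $H$ is a $2$-group of class at most $2$ and exponent at most $4$.
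\item If $n$ is odd, then $H$ is nilpotent with probability $(3+o(1))(3n)^{-1/4}$. With probability tending to $1$, it has a constituent $\Sym(3)$, and $|H|/3$ is a power of $2$.
\end{enumerate}
\end{Corollary}

This settles the three questions in the introduction of \cite{RDT}. We have $\sigma(n)\le 2^{n^2/16+O(n\log n)}$; the probability of nilpotency tends to $0$ for odd $n$ but not for even $n$; and the orbits of a random subgroup have bounded length, namely at most $8$. Our next theorem answers the second question of Erd\H{o}s and Tur\'an.

\begin{Theorem}\label{CLT} Let $H$ be a uniformly random subgroup of $\Sym(n)$. Then
$$\Bigl(\frac{12}{n}\Bigr)^{1/4}\Bigl(\log|H|-\frac{3n}{8}-\sqrt{\frac n{12}}+\frac{(3n)^{1/4}}{4}\Bigr)$$
converges in distribution to a standard normal random variable.
\end{Theorem}

To adjoin an orbit to a permutation group $K$, one chooses an epimorphism from $K$ onto a quotient of a transitive group. Our key tool says that, up to a subexponential factor, counting such epimorphisms is an abelian problem.

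\begin{Theorem}\label{Containers} For each finite group $Q$ there is a constant $c_Q$ with the following property. If $n\ge2$ and $K\le\Sym(n)$, then there is a set $\mathcal L$ of at most $2^{c_Q\sqrt n(\log n)^{5/2}}$ normal subgroups of index $|Q|$ in $K$, such that every epimorphism $K\to Q$ maps some member of $\mathcal L$ onto an abelian group.
\end{Theorem}

The proof rests on an idea from learning theory, due to N. Alon, S. Hanneke, R. Holzman and S. Moran \cite{AHHM}. The theorem shows that $K$ can have many extensions by a short orbit only if a subgroup of bounded index in $K$ has an abelian quotient of large rank. Apart from eleven small constituents, that subgroup then has even more extensions by orbits of length $2$ or $3$. This comparison gives a new proof of Pyber's conjecture, and a second application of it gives Theorem \ref{Structure}. No result of \cite{RDT} is used. The classification of finite simple groups enters through the results which we quote on primitive, transitive and simple groups.

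The paper is arranged as follows. Section 2 contains preliminary material. In Section 3 we prove Theorem \ref{Containers} and introduce the weight of a finite group, which we bound for transitive groups in Section 4. Section 5 deals with long orbits, and Section 6 with groups built from the eleven small constituents. Theorems \ref{Main} and \ref{Structure} are proved in Section 7, and the remaining results in Section 8.

\medskip
\noindent{\bf Notation:} All groups and modules are finite, and maps act on the right. We write $d(G)$ for the minimal number of generators of a group $G$, and $d_G(V)$ for that of a $G$-module $V$. The subgroup generated by the squares in $G$ is $G^2$, and $O(G)$ is the largest normal subgroup of odd order. Both $A\ll B$ and $B\gg A$ mean $A=O(B)$. We set $\sigma(0)=\widetilde\sigma(0)=1$.

\section{Preliminaries}
\subsection{Adjoining orbits}
By Goursat's lemma, the subdirect products of $K\times T$ correspond bijectively to the pairs consisting of a normal subgroup $M$ of $T$ and an epimorphism $K\to T/M$.

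We will count subgroups and conjugacy classes together. For a set $\mathcal X$ of subgroups of $\Sym(n)$ which is closed under conjugation, let $\nu_1(\mathcal X):=|\mathcal X|/n!$, and let $\nu_2(\mathcal X)$ be the number of classes in $\mathcal X$. The symbol $\nu$ stands for either function, and we call $\nu(\mathcal X)$ the \emph{mass} of $\mathcal X$.

\begin{Lemma}\label{Extend} Let $\mathcal Y$ be a set of subgroups of $\Sym(n-m)\times\Sym(m)$ which is invariant under $\Sym(n-m)$. Let $\mathcal K$ be the set of their projections to $\Sym(n-m)$, and $\mathcal X$ the set of their $\Sym(n)$-conjugates. If each $K\in\mathcal K$ is the projection of at most $B$ members of $\mathcal Y$, then $\nu(\mathcal X)\le B\nu(\mathcal K)$.
\end{Lemma}
\begin{proof} We have $|\mathcal X|\le|\mathcal Y|\,n!/(n-m)!$, which gives the claim for $\nu_1$. For $\nu_2$, fix representatives for the classes in $\mathcal K$. Each class in $\mathcal X$ contains a member of $\mathcal Y$ which projects onto one of them.
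\end{proof}

\subsection{Known results on permutation groups}
\begin{Theorem}[{\bf Kov\'acs and Praeger \cite{KP}}]\label{KP} Let $G\le\Sym(n)$.
\begin{enumerate}[(i)]
\item For each prime $p$, every abelian $p$-quotient of $G$ has order at most $p^{n/p}$.
\item If $G$ is a $2$-group and $|G/G'|=2^{n/2}$, then $G$ is the direct product of its transitive constituents, and each of these is $C_2$, $C_4$, $V_4$, $D_8$ or $E$.
\end{enumerate}
\end{Theorem}

Let $\pi_{ab}(G)$ be the product of the orders of the abelian composition factors of $G$.

\begin{Theorem}[{\bf \cite{Pyb}, Theorem 2.10}]\label{Pyber} If $R$ is primitive of degree $r\ge2$, then $\pi_{ab}(R)\le24^{-1/3}r^{1+c_0}$, where $c_0=2.24399\hdots$. In particular, $\log\pi_{ab}(R)\le3.25\log r-1.5$.
\end{Theorem}

The next theorem is due to A. Lucchini, F. Menegazzo and M. Morigi \cite{LMM}. For Parts (i) and (iii) with explicit constants, see \cite[Theorem 1.1 and Corollary 4.27]{Tracey}.

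\begin{Theorem}\label{LMM} The following hold for $m\ge2$, with absolute implied constants.
\begin{enumerate}[(i)]
\item If $T\le\Sym(m)$ is transitive, then $d(T)\ll m/\sqrt{\log m}$.
\item $\Sym(m)$ has $2^{O(m^2/\sqrt{\log m})}$ transitive subgroups.
\item If $H$ has index $s$ in $G$ and $V$ is an $\F_p[H]$-module, then every submodule $U$ of $V\uparrow_H^G$ satisfies $d_G(U)\ll s\dim V/\sqrt{\log 2s}$.
\end{enumerate}
\end{Theorem}

Suppose that $T$ is transitive, with a system of $s\ge2$ minimal blocks of size $r\ge2$. Let $R$ be the primitive group induced on a block by its stabiliser, and $S$ the group induced on the set of blocks. We regard $T$ as a subgroup of $R\wr S$ in the usual way.

\begin{Lemma}[{\bf \cite{Tracey}, Lemma 5.8}]\label{Layers} Let $V=X/X_0$ be a chief factor of $R$, and let $M:=(T\cap X^s)/(T\cap X_0^s)$, where the powers are direct powers. If $V$ is abelian, then $M$ is a submodule of the module induced from $V$ by a block stabiliser. Otherwise, $M$ is trivial or is a nonabelian chief factor of $T$.
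\end{Lemma}

\subsection{Eleven small groups}
\begin{Definition} A transitive group is \emph{basic} if it is permutation isomorphic to one of the groups $T$ in the table below.
\begin{center}\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|c|c|}\hline
$T$&$1$&$C_2$&$C_3$&$\Sym(3)$&$C_4$&$V_4$&$D_8$&$C_5$&$D_{10}$&$AGL_1(5)$&$E$\\\hline
degree&1&2&3&3&4&4&4&5&5&5&8\\\hline
$\dim T/T^2$&0&1&0&1&1&2&2&0&1&1&4\\\hline
\end{tabular}\end{center}
For basic $T$ of degree $m$, let $N(T)$ be the normaliser of $T$ in $\Sym(m)$, and let $\Gamma(T)$ be the group which $N(T)$ induces on $T/T^2$.
\end{Definition}

\begin{Lemma}\label{Small} For $T=1$, $C_2$, $\Sym(3)$, $V_4$, $D_8$, $E$, the pair $(|N(T)|,|\Gamma(T)|)$ is $(1,1)$, $(2,1)$, $(6,1)$, $(24,6)$, $(8,1)$, $(384,12)$ respectively. The kernel of the action of $N(E)$ on $E/E^2$ is $E$.
\end{Lemma}
\begin{proof} Only $E$ needs comment. Let $Z:=Z(E)=E^2$. A point stabiliser $X$ is a complement to $Z$ in the preimage of a totally singular $2$-space of $E/Z$. We have $N_E(X)=XZ$. So the four complements are conjugate, and the centraliser of $E$ in $\Sym(8)$ is $Z$. The group $\Out(E)=O_4^+(2)$ has order $72$, is faithful on $E/Z$, and permutes the six totally singular $2$-spaces transitively. Thus $E$ is unique up to conjugacy in $\Sym(8)$, and $N(E)/E$ is the stabiliser of one of these spaces, of order $12$.
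\end{proof}

\subsection{Counting subspaces}
The number of $k$-subspaces of $\F_q^d$ lies between $q^{k(d-k)}$ and $4q^{k(d-k)}$. Its product formula gives $\Gal_h\sim\theta_h2^{h^2/4}$. Also, for $j\ge0$,
\begin{align}\label{Moments}\sum_{U\le\F_2^d}2^{j\dim U}\le4\sum_k2^{k(d+j-k)}\ll2^{(d+j)^2/4}.\end{align}
To count conjugacy classes, we need a weighted version of the estimate used to enumerate binary codes (compare \cite{Wild}).

\begin{Lemma}\label{Burnside} Let $V=\F_2^d$ be a direct sum of nonzero subspaces of dimension at most $4$, and let $\Gamma\le GL(V)$ permute these subspaces. If $0\le j\le d/8$, then
$$\sum_{1\ne g\in\Gamma}\ \sum_{U=U^g}2^{j\dim U}\ll2^{(d+j)^2/4-d/20}.$$
\end{Lemma}
\begin{proof} Suppose that $g-1$ has rank $u\ge1$. Then $g$ fixes all but at most $2u$ of the summands pointwise, so there are $d^{O(u)}$ such elements in $\Gamma$.

Consider the spaces $\ker f(g)^i/\ker f(g)^{i-1}$, for $f\in\F_2[x]$ irreducible and $i\ge1$. One of these is $\ker(g-1)$, of dimension $\lambda_0:=d-u$. Let $\lambda_1,\hdots,\lambda_l$ be the $\F_2$-dimensions of the other nonzero ones, and let $e_0=1,e_1,\hdots,e_l$ be the degrees of the corresponding polynomials. Then $\lambda_1+\hdots+\lambda_l=u$, so $l\le u$. If $e_i=1$ then $\lambda_i\le\lambda_0$. Hence $\lambda_i/e_i\le\max\{d-u,d/2\}\le d-u/2$ for all $i$.

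We use Birkhoff's formula (see \cite{Butler} and \cite[Chapter II]{Mac}). Over a discrete valuation ring with residue field $\F_q$, a module whose type has conjugate partition $(a_i)$ has
$$\prod_iq^{b_{i+1}(a_i-b_i)}\binom{a_i-b_{i+1}}{b_i-b_{i+1}}_q\le\prod_{a_i>0}4q^{b_i(a_i-b_i)}$$
submodules whose type has conjugate partition $(b_i)$. So the number of $g$-invariant subspaces $U$ for which the dimensions above are $\mu_0,\hdots,\mu_l$ is at most $\prod_i4\cdot2^{\mu_i(\lambda_i-\mu_i)/e_i}$. There are $d^{O(u)}$ choices for the $\mu_i$, and
\begin{align*}\sum_{i=0}^l\Bigl(\frac{\mu_i(\lambda_i-\mu_i)}{e_i}+j\mu_i\Bigr)&\le\frac{(\lambda_0+j)^2}4+\sum_{i=1}^l\Bigl(\frac{\lambda_i^2}{4e_i}+j\lambda_i\Bigr)\\&\le\frac{(d+j)^2}4-\frac{du}8+\frac{ju}2\le\frac{(d+j)^2}4-\frac{du}{16}.\end{align*}
Summing over $g$ gives the result.
\end{proof}

\section{Epimorphisms onto a fixed finite group}
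\subsection{Partial functions}
Let $\mathcal F$ be a set of partial functions from a finite set $X$ to $\{0,1\}$. Two partial functions \emph{conflict} if at some point both are defined and their values differ. A subset $Y$ of $X$ is \emph{shattered} by $\mathcal F$ if every function $Y\to\{0,1\}$ is a restriction of a member of $\mathcal F$. Let $\sh(\mathcal F)$ be the number of shattered subsets. The following is a form of the quasipolynomial Sauer--Shelah lemma \cite[Theorem 12]{AHHM}, and the proof is adapted from there.

\begin{Lemma}\label{Sauer} If $\mathcal F$ is nonempty and its members conflict pairwise, then $|\mathcal F|\le(|X|+1)^{\log\sh(\mathcal F)}$.
\end{Lemma}
\begin{proof} We use induction on $\sh(\mathcal F)$. We may assume that $|\mathcal F|\ge2$, so that $\sh(\mathcal F)\ge2$. Let $\mathcal F_{x,i}$ consist of the members of $\mathcal F$ with value $i$ at $x$. A set $Y$ shattered by $\mathcal F_{x,0}$ or $\mathcal F_{x,1}$ omits $x$, and if $Y$ is shattered by both, then $\mathcal F$ shatters $Y\cup\{x\}$. Thus $\sh(\mathcal F_{x,0})+\sh(\mathcal F_{x,1})\le\sh(\mathcal F)$, and we can choose $i(x)$ with $\sh(\mathcal F_{x,i(x)})\le\sh(\mathcal F)/2$.

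If two functions conflict at $x$, then one of them lies in $\mathcal F_{x,i(x)}$. So these sets cover all but at most one member of $\mathcal F$. By induction, $|\mathcal F|\le1+|X|(|X|+1)^{\log\sh(\mathcal F)-1}$, and the result follows.
\end{proof}

\subsection{The proof of Theorem \ref{Containers}}
\begin{proof}[Proof of Theorem \ref{Containers}] In this proof, constants may depend on $Q$. Choose a longest sequence $\phi_1,\hdots,\phi_t$ of epimorphisms $K\to Q$ such that $(\ker\phi_i)\phi_j$ is nonabelian whenever $i<j$. The set $\mathcal L$ of their kernels has the required property, by maximality. We must bound $t$.

Fix a generating set for $K$ of size at most $\log|K|\le n\log n$. Let $W$ be the set of products of at most $2|Q|$ generators and their inverses. By Schreier's lemma, every subgroup of index $|Q|$ in $K$ is generated by its intersection with $W$. Let $X$ be the set of quadruples $(g,g',a,b)$, where $g,g'\in W$, and $a,b\in Q$ do not commute. Then $|X|\le n^{O(1)}$. Define partial functions on $X$ by
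$$f_i(g,g',a,b):=\begin{cases}0&\text{if }(g\phi_i,g'\phi_i)=(1,1),\\1&\text{if }(g\phi_i,g'\phi_i)=(a,b).\end{cases}$$
If $i<j$, then two elements of $W\cap\ker\phi_i$ have noncommuting images under $\phi_j$. Thus $f_i$ and $f_j$ conflict.

Suppose that the $f_i$ shatter a set of size $v$. This set contains $k\ge v/|Q|^2$ quadruples $(g_1,g_1',a,b),\hdots,(g_k,g_k',a,b)$ with the same $a$ and $b$. Consider the commutators $[g_i,g_j']$, for $1\le i<j\le k$. Given $i<j$, one of our epimorphisms maps both $(g_i,g_i')$ and $(g_j,g_j')$ to $(a,b)$, and maps the other $k-2$ pairs to $(1,1)$. It maps $[g_i,g_j']$ to $[a,b]\ne1$, and kills all the other commutators. So none of these $\binom k2$ elements lies in the subgroup generated by the rest, and $\binom k2\le\log|K|\le n\log n$.

Hence $v\ll\sqrt{n\log n}$, and the logarithm of the number of shattered sets is $O(\sqrt n(\log n)^{3/2})$. Lemma \ref{Sauer} now gives $\log t\ll\sqrt n(\log n)^{5/2}$.
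\end{proof}

\subsection{The weight of a finite group}
\begin{Definition} Let $G$ be a group.
\begin{enumerate}[(a)]
\item For an $\F_p[G]$-module $V$, let $\rk_G(V)$ be the maximum of $d_G(U)$ over all submodules $U$ of $V$.
\item For a $G$-module $A$, let $w_G(A)$ be the minimum of $\sum_i\rk_G(A_i/A_{i-1})\log p_i$ over all series $0=A_0\le\hdots\le A_l=A$ of submodules in which $A_i/A_{i-1}$ is an elementary abelian $p_i$-group.
\item The \emph{weight} $w(G)$ is the maximum of $w_G(N/M)$ over all normal subgroups $M\le N$ of $G$ with $N/M$ abelian. We call such a group $N/M$ an \emph{abelian normal section}.
\end{enumerate}
\end{Definition}

Note that $\rk_G$ does not increase on passing to a submodule or a quotient. Also, $w_G(A)\le\log|A|$, and $w_G(A)\le w_G(B)+w_G(A/B)$ for each submodule $B$ of $A$.

\begin{Lemma}\label{Homs} Let $X$ and $A$ be $G$-modules, and let $V$ be an $\F_p[G]$-module. Then $|\Hom_G(X,V)|\le|X/pX|^{\rk_G(V)}$ and $|\Hom_G(X,A)|\le2^{d(X)w_G(A)}$.
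\end{Lemma}
\begin{proof} Let $S$ be an irreducible $\F_p[G]$-module, occurring $u$ times in the socle of $V$. Since $S^{\oplus u}$ is generated by $\rk_G(V)$ elements,
$$|\Hom_G(S,V)|=|\Hom_G(S,S)|^u=|\Hom_G(S^{\oplus u},S)|\le|S|^{\rk_G(V)}.$$
By left exactness, the first bound follows on multiplying over the composition factors of $X/pX$. The second follows from the first on multiplying over a series for $A$, since $|X/pX|\le p^{d(X)}$.
\end{proof}

Let $\rho_q(K)$ be the maximum of $d(L/L')$ over the normal subgroups $L$ of index at most $q$ in $K$.

\begin{Proposition}\label{OneOrbit} Let $|T|\le q$, and let $K$ be a permutation group of degree at most $n$. Then $K\times T$ has at most $2^{w(T)\rho_q(K)+O(n^{2/3})}$ subdirect products, where the implied constant depends only on $q$.
\end{Proposition}
\begin{proof} It suffices to count the epimorphisms $\phi$ from $K$ onto a fixed quotient $Q$ of $T$. With $\mathcal L$ as in Theorem \ref{Containers}, choose $L\in\mathcal L$, the abelian normal subgroup $A=L\phi$ of $Q$, and the values of $\phi$ on a fixed transversal to $L$ in $K$. There are $2^{O(n^{2/3})}$ choices. These data determine the action of $K$ on $A$ through $\phi$, since $L$ acts trivially. As $\phi$ is onto, $w_K(A)=w_Q(A)\le w(T)$. Finally, $\phi$ is determined by its restriction to $L$, which lies in $\Hom_K(L/L',A)$. Now apply Lemma \ref{Homs}.
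\end{proof}

\section{The weight of a transitive permutation group}
The aim of this section is to prove the following.

\begin{Theorem}\label{Weight} If $T$ is transitive of degree $m$ and is not basic, then $w(T)<\lfloor m/2\rfloor$.
\end{Theorem}

We need two lemmas.

\begin{Lemma}\label{Derangement} Let $V=V_1\oplus\hdots\oplus V_s$ be an $\F_p[G]$-module, where $s\ge2$ and $G$ permutes the summands transitively. Then $\rk_G(V)\le\lfloor s/2\rfloor\dim V_1$.
\end{Lemma}
\begin{proof} Some $g\in G$ fixes no summand, and so has at most $\lfloor s/2\rfloor$ cycles on the summands. Thus $V$ is generated by $\lfloor s/2\rfloor\dim V_1$ elements as an $\F_p[x]$-module, with $x$ acting as $g$. Since $\F_p[x]$ is a principal ideal domain, so is every submodule.
\end{proof}

\begin{Lemma}\label{Primitive} Let $R$ be primitive of degree $r\ge3$.
\begin{enumerate}[(i)]
\item Take a chief series for $R$ passing through a normal subgroup $X$. Let $z$ be the product of the orders of those factors below $X$ which are centralised by $X$. Then $\log z\le r-1.4$.
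\item If $R$ is not basic, then $w(R)<\lfloor r/2\rfloor$.
\end{enumerate}
\end{Lemma}
\begin{proof} Put $\beta:=\max\{r,\pi_{ab}(R)/r\}$ if $R$ is affine, and $\beta:=\pi_{ab}(R)$ otherwise. Then $z\le\beta$, since the socle of an affine group is its unique minimal normal subgroup and is self-centralising. Taking $X=N$ and a series through $M$, we see that each abelian normal section $N/M$ has order at most $\beta$. So $w(R)\le\log\beta$.

If $R$ is affine and $r\ge16$, then $\log\beta\le2.25\log r-1.5<\lfloor r/2\rfloor$ by Theorem \ref{Pyber}. If $R$ is not affine and $r\ge30$, then $\log\beta\le3.25\log r-1.5<\lfloor r/2\rfloor$. If $R$ is affine of prime degree, then $\beta=r$. If $R$ is not affine and $r\le29$, then the socle of $R$ has index at most $r$ (see \cite[Appendix B]{DM}), so $\beta\le r$. Since $\log r<\lfloor r/2\rfloor\le r-1.4$ for $r\ge6$, we are left with the groups of degree at most $5$, and the affine groups of degree $8$ and $9$.

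For these groups, with $r=3,4,5,8,9$, we have $\beta\le3,6,5,24,48$ respectively, which proves (i). For (ii), the nontrivial abelian normal sections of $\Alt(4)$ and $\Sym(4)$ are irreducible modules over $\F_2$ or $\F_3$, so these groups have weight $\log3<2$. The groups $\Alt(5)$ and $\Sym(5)$ have weight at most $1$. Finally, if $R$ is affine of degree $8$ or $9$, then a nontrivial abelian normal section is either the socle or an abelian section of $GL_3(2)$ or $GL_2(3)$. So it has order less than $16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Weight}] We use induction on $m$. By Lemma \ref{Primitive}, we may assume that $T$ is imprimitive. Write $T\le R\wr S$ and $m=rs$ as in Section 2.2, and let $B$ be the kernel of $T\to S$. By induction, or by the orders of the abelian normal sections when $S$ is basic, we have $w(S)\le s/2$ if $s\ne3$. If $s=3$, then $w(S)=\log3<s/2+0.1$.

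Let $A=N/M$ be an abelian normal section of $T$. Put $Y:=N\cap B$ and $A_0:=YM/M$. Then $A/A_0\cong NB/MB$ is an abelian normal section of $S$. Since $Y\unlhd T$, the coordinate projections of $Y$ are all equal to one normal subgroup $X$ of $R$. Let $1=X_0<\hdots<X_l=X$ be part of a chief series for $R$, and put $V_i:=X_i/X_{i-1}$ and $Y_i:=Y\cap X_i^s$. The images of the $Y_i$ form a series of submodules of $A_0$. Its $i$th factor $F_i$ is an abelian quotient of $Y_i/Y_{i-1}\le V_i^s$, and is centralised by $Y$. There are three possibilities.
\begin{enumerate}
\item $V_i$ is nonabelian. Then $Y_i/Y_{i-1}$ is trivial or subdirect in $V_i^s$. So it is perfect, and $F_i$ is trivial.
\item $V_i$ is abelian, and is not centralised by $X$. By Clifford's theorem, $V_i$ has no trivial $X$-composition factor. So $V_i^s$ has no trivial $Y$-composition factor, and again $F_i$ is trivial.
\item $V_i$ is centralised by $X$. Then $w_T(F_i)\le\lfloor s/2\rfloor\log|V_i|$, by Lemma \ref{Derangement}.
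\end{enumerate}
With $z$ defined as in Lemma \ref{Primitive}, we conclude that
\begin{align}\label{Step} w_T(A)\le w(S)+\lfloor s/2\rfloor\log z.\end{align}

Suppose that $r\ge3$. If $s$ is even, then (\ref{Step}) gives $w_T(A)\le s(r-0.4)/2<\lfloor m/2\rfloor$. If $s$ is odd, it gives
$$w_T(A)\le\frac s2+0.1+\frac{(s-1)(r-1.4)}2=\frac m2-\frac s5-\frac r2+0.8<\frac{m-1}2.$$

So assume that $r=2$. Then $z\le2$, and (\ref{Step}) gives $w_T(A)<s$ unless $S$ is basic of even degree. In that case $T$ is a $2$-group. Suppose that $w_T(A)\ge m/2$. Then $|A|\ge2^{m/2}$. By Theorem \ref{KP}, $A=N/N'$ has order $2^{m/2}$, and $N$ is the direct product of its transitive constituents $N_1,\hdots,N_u$, each of which is basic. If $u\ge2$, then $T$ permutes the summands $N_i/N_i'$ of $A$ transitively. Lemma \ref{Derangement}, applied to the modules $2^iA/2^{i+1}A$, then gives $w_T(A)\le m/4$, a contradiction.

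Thus $N$ is transitive. Since transitive $2$-groups of degree $4$ are basic, we have $m=8$, $N=E$ and $\rk_T(A)=4=\dim A$. This forces $T$ to act trivially on $A$, since a vector which is not fixed generates a submodule of dimension at least $2$. By Lemma \ref{Small}, $T=E$, contrary to hypothesis.
\end{proof}

\section{Long orbits}
Reductions to bounded orbits appear in \cite{Tracey} and \cite[Section 6]{RDT}. We need a version which removes one orbit at a time, with no additional error term.

\begin{Proposition}\label{Long} There is an absolute constant $C\ge8$ with the following property. If $C<m\le n$ and $K\le\Sym(n-m)$, then at most $2^{mn/100}$ subgroups of $K\times\Sym(m)$ project onto $K$ and act transitively on the last $m$ points.
\end{Proposition}
\begin{proof} By Theorem \ref{LMM} Part (ii), it suffices to fix a transitive group $T\le\Sym(m)$, and to show that $K\times T$ has $2^{O(mn/\sqrt{\log m})}$ subdirect products.

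Apply Lemma \ref{Layers} to $T$, then to its action on the blocks, and so on, and take a chief series for the primitive group at which this process stops. We obtain a normal series $1=T_0<\hdots<T_l=T$, in which each $M_i:=T_i/T_{i-1}$ is elementary abelian or is a nonabelian chief factor. Consider a stage with $s$ blocks of size $r$, where $s=1$ at the last stage. By Theorems \ref{Pyber} and \ref{LMM} Part (iii), the abelian factors from this stage satisfy
$$\sum\log|M_i|\ll s\log r\le rs\qquad\text{and}\qquad\sum\rk_T(M_i)\ll\frac{s\log r}{\sqrt{\log2s}}\ll\frac{rs}{\sqrt{\log rs}}.$$
The degree $rs$ is at least halved from each stage to the next. Hence
\begin{align}\label{Sums}\sum_{M_i\text{ abelian}}\log|M_i|\ll m\qquad\text{and}\qquad\sum_{M_i\text{ abelian}}\rk_T(M_i)\ll\frac m{\sqrt{\log m}}.\end{align}

For a subdirect product $H$ of $K\times T$, let $H_i$ be its image in $K\times T/T_i$, so that $H_l=K$ and $H_0=H$. Fix $G:=H_i$, and put $M:=M_i$. We bound the number of possibilities for $H_{i-1}$. Let $G_0\le K$ be the kernel of $G\to T/T_i$. Note that $W:=H_{i-1}\cap M$ is normal in $T/T_{i-1}$.

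Suppose first that $M$ is an elementary abelian $p$-group, and put $g:=\rk_T(M)$. There are at most $|M|^g$ choices for $W$. Given $W$, the group $H_{i-1}/W$ is a complement to $M/W$ in a fixed extension of $M/W$ by $G$, so there are at most $|Z^1(G,M/W)|$ choices for it. By restricting cocycles to $G_0$, and using Lemma \ref{Homs} and Theorem \ref{KP}, we get
$$|Z^1(G,M/W)|\le|Z^1(T/T_i,M/W)|\,|\Hom_G(G_0/G_0',M/W)|\le|M|^{d(T)}2^{ng}.$$
By (\ref{Sums}) and Theorem \ref{LMM} Part (i), the abelian factors contribute $2^{O(mn/\sqrt{\log m})}$ in total.

Suppose next that $M$ is a direct product of $u$ copies of a nonabelian simple group $U$. If $W=M$, then $H_{i-1}$ is determined. Otherwise $W=1$, and $H_{i-1}$ is determined by an epimorphism $\psi:G\to T/T_{i-1}$ lifting the given map to $T/T_i$. We have $G_0\psi=M$. The restriction of $\psi$ to $G_0$ determines how $x\psi$ acts on $M$, for each $x\in G$. Since $x\psi$ is known modulo $M$ and $Z(M)=1$, this restriction determines $\psi$. Now $G_0$ has at most $\log|G_0|\le n^2$ normal subgroups with quotient $U$, and $|\Aut(U)|\le|U|^2$ because $U$ is $2$-generated. So there are at most $1+n^{2u}|M|^2$ choices for $H_{i-1}$. The numbers $u$ sum to at most $\log|T|\le m\log m$. Thus the nonabelian factors contribute $2^{O(m(\log n)^2)}$ in total, and the proof is complete.
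\end{proof}

\section{Groups with basic constituents}
A \emph{type} of degree $n$ is a multiset $\tau$ of basic groups whose degrees sum to $n$. Write $\tau_T$ for the multiplicity of $T$ in $\tau$, and put
$$\kappa_1(\tau):=\prod_T\frac1{\tau_T!\,|N(T)|^{\tau_T}},\qquad\kappa_2(\tau):=\prod_T\frac1{\tau_T!\,|\Gamma(T)|^{\tau_T}}.$$
We write $\kappa$ for $\kappa_i$ when $\nu=\nu_i$. A permutation group has type $\tau$ if $\tau$ is the multiset of its transitive constituents. Let $u(n)$ be the sum of $\kappa(\tau)$ over the types of the standard groups of degree $n$. By Lemma \ref{Small}, $u(n)$ is the coefficient of $y^h$ which appears in the corresponding line of Theorem \ref{Main}. Set
$$\Lambda(n):=\Gal_h\,u(n).$$
The main result of this section is as follows.

\begin{Proposition}\label{BasicCount} There is a constant $\delta>0$ such that the standard subgroups of $\Sym(n)$ have mass $(1+O(2^{-\delta n}))\Lambda(n)$, and the non-standard subgroups whose transitive constituents are all basic have mass $O(2^{-\delta n})\Lambda(n)$.
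\end{Proposition}

\subsection{Saturated groups}
Let $K\le\Sym(n)$ have type $\tau$, and let $D$ be the direct product of its transitive constituents. Call $K$ \emph{saturated} if $K\ge D^2$. Standard groups are saturated, since for them $D^2=D'$.

There are $n!\,\kappa_1(\tau)$ possibilities for $D$, and they are all conjugate. The saturated groups belonging to $D$ correspond to the subspaces $U$ of $D/D^2$ which project onto each summand $T/T^2$. Their conjugacy classes correspond to the orbits, on these subspaces, of the group $\Gamma$ induced on $D/D^2$ by the normaliser of $D$. If $K$ has $t$ orbits of odd length, then
\begin{align}\label{GammaOrder}\kappa_2(\tau)\le1/|\Gamma|\le t!\,\kappa_2(\tau),\end{align}
since only constituents of odd degree can satisfy $T=T^2$.

\subsection{Groups of a given type}
\begin{Lemma}\label{TypeBound} Let $\tau$ be a type of degree $n$, where $n$ is sufficiently large.
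\begin{enumerate}[(i)]
\item The groups of type $\tau$ have mass at most $\kappa(\tau)2^{h^2/4+O((\log n)^2)}$.
\item If $\tau_E\ge n/16$, then the non-standard groups of type $\tau$ have mass at most $\kappa(\tau)2^{h^2/4-n/1000}$.
\end{enumerate}
\end{Lemma}
\begin{proof} Let $H$ have type $\tau$, with transitive constituents $T_i$ of degree $m_i$.

\medskip\noindent{\bf Step 1: Reduction to a saturated group.} Let $I$ be a maximal set of orbits of length $3$ or $5$ such that $H$ acts faithfully on the remaining points, and let $H_1$ be the group induced on those points. If $i\notin I$ and $m_i=p\in\{3,5\}$, then $H_1\cap T_i\ne1$ by maximality. So $H_1$ contains the unique minimal normal subgroup $C_p$ of $T_i$. Thus $O(H_1)=\prod_{i\notin I}O(T_i)$, and $\ol H:=H_1/O(H_1)$ is a subdirect product of the $2$-groups $\ol T_i:=T_i/O(T_i)$, for $i\notin I$.

Call an orbit $i\notin I$ \emph{special} if $\ol T_i$ is isomorphic to $C_4$, $D_8$ or $E$. In that case $\ol T_i^{\,2}$ has order $2$, and is the unique minimal normal subgroup of $\ol T_i$. The other $\ol T_i$ are elementary abelian. Let $J$ be a maximal set of special orbits such that $\ol H$ projects injectively to the product of the other $\ol T_i$. By maximality, the image $\ol K$ contains $\ol T_i^{\,2}$ for every $i\notin I\cup J$. Hence the group $K$ induced by $H$ on the orbits outside $I\cup J$ is saturated, and $K/O(K)=\ol K$. Let $\tau'$ be the type of $K$, and let $U\le\F_2^d$ be the corresponding subspace.

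We fix the multisets of constituents on $I$ and on $J$, which can be done in $n^{O(1)}$ ways. This determines $\tau'$, $d$, and the following parameters.
\begin{itemize}
\item $a$ is the number of points in the orbits of $I$.
\item $t$ is the number of orbits of odd length outside $I$, and $t'$ is the number of these which are not fixed points.
\item $j:=|J|$, and $z$ is the number of special orbits outside $J$.
\item $b:=a+t$ and $h_1:=(n-b)/2=\sum_{i\notin I}\lfloor m_i/2\rfloor$.
\item $b':=b-\eps=2(h-h_1)$ and $c:=h_1-2j-d$.
\end{itemize}
We have $\dim T_i/T_i^2\le\lfloor m_i/2\rfloor$ for all $i$. Also, $\lfloor m_i/2\rfloor\ge2$ for special $i$, and $\lfloor m_i/2\rfloor=4$ if $T_i=E$. Therefore
\begin{align}\label{Budget} b'\ge0,\qquad c\ge0,\qquad z+j+\tau_E\le h_1/2.\end{align}
If $b'=c=j=0$, then $H=K$ has $\eps$ orbits of odd length, and $\dim T_i/T_i^2=\lfloor m_i/2\rfloor$ for all $i$. So in this case $H$ is standard.

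\medskip\noindent{\bf Step 2: Recovering $H$ from $K$.} The group $H_1$ is determined by $K$, together with an epimorphism $\ol K\to\ol T_i$ for each $i\in J$. Each of these $\ol T_i$ has a faithful irreducible complex character. So the kernel of such an epimorphism is the kernel of an irreducible character of $\ol K$, and the number of epimorphisms is at most $|\Aut(\ol T_i)||\ol K|\ll2^{\dim U+z}$.

Similarly, $H$ is determined by $H_1$, together with an epimorphism $\phi:H_1\to T_i$ for each $i\in I$. Put $p:=m_i$, and write $H_1=O(H_1)P$, where $P$ is a Sylow $2$-subgroup. There are at most $p^{t'}$ choices for the restriction of $\phi$ to $O(H_1)$. This restriction maps onto $C_p$, which is self-centralising in $T_i$, so it determines $\phi$ modulo $C_p$. Then $\phi$ is determined by the Sylow $2$-subgroup $P\phi$ of $T_i$, for which there are at most $p$ choices. Since $\log p\le0.53p$, there are at most $2^{0.53a(t'+1)}$ possibilities for $H$, given $H_1$.

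We now apply Lemma \ref{Extend} for each value of $\dim U$, and sum. Note that $\kappa(\tau')\le(384n)^{|I|+j}\kappa(\tau)$. If $\nu=\nu_1$, then by (\ref{Moments}) the groups under consideration have mass at most
\begin{align}\label{Mass}\kappa(\tau)\,n^{O(b'+j+1)}\,2^F,\qquad\text{where }F:=0.53at'+\frac{(d+j)^2}4+jz.\end{align}
If $\nu=\nu_2$ and $j\le d/8$, the same bound follows from the orbit-counting lemma, together with (\ref{Moments}), Lemma \ref{Burnside} and (\ref{GammaOrder}). If $\nu=\nu_2$ and $j>d/8$, it holds with an extra factor $n!$, since $\nu_2\le n!\,\nu_1$ and $\kappa_1\le\kappa_2$.

\medskip\noindent{\bf Step 3: Bounding $F$.} By (\ref{Budget}), and since $2j+c\le h_1$,
\begin{align}\label{Even}\frac{(d+j)^2}4+jz\le\frac{(h_1-j-c)^2}4+j\Bigl(\frac{h_1}2-j-\tau_E\Bigr)\le\frac{h_1^2}4-\frac{ch_1}4-\frac{3j^2}4-j\tau_E.\end{align}
Next, we claim that
\begin{align}\label{Odd}\frac{h_1^2}4+0.53at'\le\frac{h^2}4-\frac{b'n}{200}.\end{align}
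If $b'=0$, then $a=0$ and this is clear. If $b'>0$ and $b\le100$, then the left hand side is $h^2/4-b'n/8+O(1)$. So suppose that $b>100$. Since $n\ge a+3t'$ and $n-b\ge2t'$, we have $b(2n-b)\ge(a+t')(a+5t')\ge10at'$. The left hand side of (\ref{Odd}) is therefore at most
$$\frac{n^2}{16}-\Bigl(\frac1{16}-0.053\Bigr)b(2n-b)\le\frac{h^2}4+\frac n8-0.0095bn,$$
and the claim follows.

If $b'\le h$ then $h_1\ge h/2$, while if $b'>h$ then $b'>c$. In both cases, (\ref{Even}) and (\ref{Odd}) give
$$F\le\frac{h^2}4-\Delta,\qquad\text{where }\Delta:=\frac{(b'+c)n}{400}+\frac{3j^2}4+j\tau_E.$$
If $j>d/8$, then $h=b'/2+d+2j+c\le10(b'+c+j)$. So $\Delta\gg n^2$, and $n!\le2^{\Delta/2}$. Thus, in every case, (\ref{Mass}) bounds the mass by
$$\kappa(\tau)\,n^{O(b'+j+1)}\,2^{h^2/4-\Delta/2}.$$
This proves (i). For (ii), note that if $\tau_E\ge n/16$ then $\Delta\ge(b'+c+j)n/400$, and that $b'+c+j\ge1$ when $H$ is not standard.
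\end{proof}

\begin{proof}[Proof of Proposition \ref{BasicCount}] Let $\tau$ be the type of a standard group, so that $D/D^2$ has dimension $h$. A subspace which fails to project onto some summand lies in one of at most $15h$ hyperplanes. So there are at most $15h\,\Gal_{h-1}\ll h2^{-h/2}\Gal_h$ such subspaces. Also $1/|\Gamma|=\kappa_2(\tau)$, by (\ref{GammaOrder}). Using Lemma \ref{Burnside} with $j=0$, we see that the standard groups of type $\tau$ have mass $(1+O(2^{-h/20}))\kappa(\tau)\Gal_h$. This proves the first assertion.

For the second, let $\gamma:=1/384$ if $\nu=\nu_1$, and $\gamma:=1/12$ if $\nu=\nu_2$. Define $x>1$ by $\gamma x^8=n/8$. All basic groups other than $E$ have degree at most $5$. Hence, summing over the types of all degrees with $\tau_E=k$,
$$\sum_{\tau_E=k}\kappa(\tau)x^{\deg\tau}=\frac{(n/8)^k}{k!}\,e^{O(n^{5/8})}.$$
Thus the sum of $\kappa(\tau)$ over the types of degree $n$ is at most $x^{-n}e^{n/8+o(n)}$. Since $(n/8)^k\le2^{n/16}(n/16)^k$ for $k<n/16$, the sum over those with $\tau_E<n/16$ is at most $x^{-n}e^{n/8+o(n)}(2/e)^{n/16}$. On the other hand, some standard group of degree $n$ has $\tau_E=\lfloor n/8\rfloor$, so Stirling's formula gives $u(n)\ge x^{-n}e^{n/8}n^{-O(1)}$. The two sums are therefore at most $2^{o(n)}u(n)$ and $(2/e)^{n/16}2^{o(n)}u(n)$ respectively. The result now follows from Lemma \ref{TypeBound}, using Part (i) when $\tau_E<n/16$, and Part (ii) otherwise.
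\end{proof}

\section{The proofs of Theorems \ref{Main} and \ref{Structure}}
Fix an integer $C$ as in Proposition \ref{Long}, and put $q:=C!$ and $\rho:=\rho_q$. Let $\mathcal T$ be the finite set of transitive subgroups of $\Sym(m)$, for $m\le C$, which are not basic.

\subsection{A first estimate}
The following lemma makes the comparison with orbits of length $2$ and $3$ which was described in Section 1.

\begin{Lemma}\label{Compare} For every integer $N\ge0$ and every real number $x\ge0$,
$$\sum_{K\le\Sym(N)}2^{x\rho(K)}\le2^{xN/5}\sigma(N)+2(N!)^{\log q}\,\sigma(N+\lfloor2x\rfloor+3).$$
\end{Lemma}
\begin{proof} For each $K$, choose a prime $p$, and a subgroup $L$ of index at most $q$ which maps onto $C_p^{\rho(K)}$. If $p\ge5$, then $\rho(K)\le N/5$ by Theorem \ref{KP}. These groups account for the first term.

Now fix $p\in\{2,3\}$, and put $k:=\lceil x/\log p\rceil$, so that $pk\le2x+3$. Then $2^{x\rho(K)}\le|\Hom(L,C_p^k)|$. View $C_p^k$ as a subgroup of $\Sym(pk)$. The graph of a homomorphism $L\to C_p^k$ is then a subgroup of $\Sym(N+pk)$, and it determines both $L$ and the homomorphism. So $\sum_L|\Hom(L,C_p^k)|\le\sigma(N+pk)$. Finally, each $L$ arises from at most $(N!)^{\log q}$ groups $K$, since $K$ is generated by $L$ and $\lfloor\log q\rfloor$ further elements.
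\end{proof}

We can now recover the upper bound conjectured by Pyber, and first proved in \cite{RDT}.

\begin{Proposition}\label{Coarse} We have $\sigma(n)\le2^{n^2/16+o(n^2)}$.
\end{Proposition}
\begin{proof} Fix $\xi>1/16$. We prove by induction that $\sigma(n)\le A2^{\xi n^2}$, for some constant $A\ge1$. The inductive step will hold for all $n\ge n_0$, where $n_0$ is independent of $A$, and we choose $A$ to cover the smaller degrees. Put $k:=\lceil\sqrt n\rceil$. We divide the subgroups $H$ of $\Sym(n)$ into three families, and show that each has size $o(1)A2^{\xi n^2}$.
\begin{enumerate}
\item $H$ has an orbit of length $m>C$. By Proposition \ref{Long}, the number of such groups is at most
$$\sum_{C<m\le n}n^m2^{mn/100}A2^{\xi(n-m)^2}\le A2^{\xi n^2}\sum_{m>C}\bigl(n2^{n/100-n/16}\bigr)^m.$$

\item For some $T\in\mathcal T$, of degree $m$ say, $H$ has at least $k$ transitive constituents permutation isomorphic to $T$. Put $N:=n-km$. Then $H$ is conjugate to a subdirect product of a group $K\le\Sym(N)$ and $k$ copies of $T$. Adjoin these copies one at a time. Each intermediate group $K^*$ maps onto $K$ with kernel of order at most $q^k$, so $\rho(K^*)\le\rho(K)+k\log q$. Put $x:=kw(T)$. By Proposition \ref{OneOrbit}, the number of groups $H$ is at most
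$$n!\,2^{O(kn^{2/3})}\sum_{K\le\Sym(N)}2^{x\rho(K)}.$$
Let $n':=N+\lfloor2x\rfloor+3$. By Theorem \ref{Weight}, $n-n'\ge k(m-2w(T))-3\gg\sqrt n$. So the inductive hypothesis applies to both terms in Lemma \ref{Compare}. Also $\xi N^2+xN/5\le\xi(N+2x)^2\le\xi n'^2$. The number of groups is therefore at most
$$2^{O(n^{7/6})}A2^{\xi n'^2}\le2^{O(n^{7/6})-\xi n(n-n')}A2^{\xi n^2}=o(1)A2^{\xi n^2}.$$

\item $H$ lies in neither family above. Then the orbits with non-basic constituents cover $m\ll\sqrt n$ points. Choose these points, and the group $K$ induced on the others. By Proposition \ref{BasicCount}, there are $2^{n^2/16+O(n\log n)}$ choices at most. Now $H$ is generated by $H\cap\Sym(m)$ and lifts of a fixed generating set for $K$, and both $K$ and $H\cap\Sym(m)$ can be generated by at most $n\log n$ elements. So there are at most $(m!)^{2n\log n}=2^{o(n^2)}$ possibilities for $H$, given $K$.
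\end{enumerate}
This completes the induction.
\end{proof}

\begin{Corollary}\label{Tail} Fix $\eta>0$. For large $N$, at most $2^{N^2/16-\eta^2N^2/2}$ subgroups $K$ of $\Sym(N)$ satisfy $\rho(K)>(1/4+\eta)N$.
\end{Corollary}
\begin{proof} Put $x:=\eta N$. By Lemma \ref{Compare} and Proposition \ref{Coarse}, the logarithm of the number of such groups is at most
$$\frac{(N+2x)^2}{16}-\Bigl(\frac14+\eta\Bigr)xN+o(N^2)=\frac{N^2}{16}-\frac{3\eta^2N^2}4+o(N^2),$$
as required.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorems \ref{Main} and \ref{Structure}] We first compare the values of $\Lambda$. Adding one copy of $C_2$ to a type shows that $u(n-2)\le nu(n)$. If $n$ is odd then $u(n-1)\le u(n)$, and if $n\ge4$ is even then $u(n-1)\le u(n-2)+u(n-4)$. Hence $u(n-m)\le(2n^2)^mu(n)$ for $1\le m\le n$. Also, $\lfloor(n-m)/2\rfloor\le h-\lfloor m/2\rfloor$. Since $\Gal_h$ has order of magnitude $2^{h^2/4}$, it follows that, for large $n$,
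\begin{align}\label{Ratio}\frac{\Lambda(n-m)}{\Lambda(n)}\le\begin{cases}n^{O(1)}2^{-\lfloor m/2\rfloor n/4}&\text{if }m\le C,\\2^{-mn/25}&\text{if }C<m\le n,\end{cases}\end{align}
and that $\Lambda(n)\ge2^{n^2/16-O(n\log n)}$.

Let $f(n)$ be the mass of the set of all subgroups of $\Sym(n)$, and put $M_n:=\max_{0\le k<n}f(k)/\Lambda(k)$, so that $M_n\ge1$. Let $g(n)$ be the mass of the set of subgroups having a transitive constituent which is not basic. By Theorem \ref{Weight}, we may fix $\eta>0$ such that
$$w(T)(1/4+\eta)\le\lfloor m/2\rfloor/4-2\eta$$
for every $T\in\mathcal T$, where $m$ is the degree of $T$.

Suppose that $H$ has a non-basic constituent $T$, of degree $m$, and let $K$ be the group induced on the other $n-m$ points. We apply Lemma \ref{Extend} in each of three cases, with $n$ large.
\begin{enumerate}
\item $m>C$. By Proposition \ref{Long} and (\ref{Ratio}), these groups have mass at most
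$$\sum_{C<m\le n}2^{mn/100}f(n-m)\le2^{-n/10}M_n\Lambda(n).$$
\item $m\le C$ and $\rho(K)\le(1/4+\eta)(n-m)$. By Proposition \ref{OneOrbit} and (\ref{Ratio}), these groups have mass at most
$$\sum_{m\le C}2^{(\lfloor m/2\rfloor/4-\eta)n}f(n-m)\le2^{-\eta n/2}M_n\Lambda(n).$$
\item $m\le C$ and $\rho(K)>(1/4+\eta)(n-m)$. We always have $\rho(K)\le n/2$, by Theorem \ref{KP}. So Proposition \ref{OneOrbit} and Corollary \ref{Tail} bound the mass by
$$2^{n^2/16-\eta^2n^2/2+O(n)}\le2^{-n}\Lambda(n).$$
\end{enumerate}
Hence $g(n)\ll2^{-\delta n}M_n\Lambda(n)$ for some $\delta>0$. Decreasing $\delta$ if necessary, Proposition \ref{BasicCount} gives
$$\frac{f(n)}{\Lambda(n)}=1+O(2^{-\delta n}M_n).$$
In particular $M_{n+1}\le(1+O(2^{-\delta n}))M_n$, so the sequence $M_n$ is bounded. Thus $f(n)=(1+O(2^{-\delta n}))\Lambda(n)$, which is Theorem \ref{Main}. Theorem \ref{Structure} now follows from the first assertion of Proposition \ref{BasicCount}.
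\end{proof}

\section{Random subgroups of $\Sym(n)$}
The remaining results follow from a routine saddle point estimate.

\begin{Lemma}\label{Saddle} Let $\alpha,\beta,\gamma>0$, and put $R:=(k/4\gamma)^{1/4}$. As $k\to\infty$,
$$[y^k]\exp(\alpha y+\beta y^2+\gamma y^4)\sim\frac1{\sqrt{8\pi k}}\Bigl(\frac{4\gamma e}k\Bigr)^{k/4}\exp\Bigl(\beta R^2+\alpha R-\frac{\beta^2}{8\gamma}\Bigr),$$
uniformly for $\alpha$ and $\beta$ in compact subsets of $(0,\infty)$.
\end{Lemma}
\begin{proof} Let $P(y):=\alpha y+\beta y^2+\gamma y^4$. By Cauchy's formula, the coefficient equals
$$\frac{e^{P(R)}}{2\pi R^k}\int_{-\pi}^\pi\exp\bigl(P(Re^{i\vartheta})-P(R)-ik\vartheta\bigr)\,d\vartheta.$$
For $|\vartheta|\ge\pi/4$, the integrand has modulus at most $e^{-\alpha R/4}=o(k^{-1/2})$. For $|\vartheta|\le\pi/4$, it has modulus at most $e^{-k(1-\cos4\vartheta)/4}\le e^{-k\vartheta^2/2}$. Substitute $\vartheta=x/\sqrt k$. For fixed $x$, the exponent is $-2x^2+i\beta x/\sqrt\gamma+o(1)$. By dominated convergence, the integral is $(1+o(1))\sqrt{\pi/2k}\,e^{-\beta^2/8\gamma}$, and all of the estimates are uniform.
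\end{proof}

\begin{proof}[Proof of Corollaries \ref{Closed} and \ref{KantorCor}] Let $c_k$ be the coefficient in Lemma \ref{Saddle}, where $(\alpha,\beta,\gamma)$ is $(1/2,1/6,1/384)$ or $(1,7/6,1/12)$. Put $R:=(n/8\gamma)^{1/4}$. The lemma gives $c_{h-1}\sim Rc_h$, and
$$c_h\sim\frac{R^{\eps/2}}{\sqrt{4\pi n}}\Bigl(\frac{8\gamma e}n\Bigr)^{n/8}\exp\Bigl(\beta R^2+\alpha R-\frac{\beta^2}{8\gamma}\Bigr).$$
The coefficients in Theorem \ref{Main} are $c_h+\eps c_{h-1}/6$ and $c_h+\eps c_{h-1}$ respectively. Corollary \ref{Closed} now follows from Stirling's formula, since $\Gal_h\sim\theta_h2^{h^2/4}$.

A standard group with no constituent $\Sym(3)$ is a $2$-group of class at most $2$ and exponent at most $4$. A standard group with such a constituent is not nilpotent, and its order is $3$ times a power of $2$. Only the first kind occurs for even $n$. For odd $n$, the proportion of the first kind is asymptotic to $c_h/(c_h+c_{h-1}/6)\sim6(48n)^{-1/4}=3(3n)^{-1/4}$. Corollary \ref{KantorCor} now follows from Theorem \ref{Structure}.
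\end{proof}

\begin{proof}[Proof of Theorem \ref{CLT}] By Theorem \ref{Structure}, we may take $H$ to be a random standard group, with type $\tau$ and subspace $U\le\F_2^h$. By the proof of Proposition \ref{BasicCount}, we make an error of $o(1)$ in total variation by assuming that $\tau$ has probability proportional to $\kappa_1(\tau)$, and that $U$ is a uniformly random subspace. Then $\dim U-h/2$ is bounded in probability. Also
$$\log|H|=\dim U+\tau_{D_8}+\tau_E+O(1),\qquad\tau_{C_2}+2\tau_{V_4}+2\tau_{D_8}+4\tau_E=k,$$
where $k=h-1$ if $\Sym(3)$ occurs in $\tau$, and $k=h$ otherwise. Hence $\log|H|-3n/8-X$ is bounded in probability, where
$$X:=\frac{\tau_{D_8}-\tau_{V_4}}2-\frac{\tau_{C_2}}4.$$

Condition on $k$, and put $R:=(96k)^{1/4}$. For real $\lambda$, the expected value of $e^{\lambda X}$ is
$$\frac{[y^k]\exp(\alpha(\lambda)y+\beta(\lambda)y^2+y^4/384)}{[y^k]\exp(\alpha(0)y+\beta(0)y^2+y^4/384)},$$
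where
$$\alpha(\lambda):=\frac{e^{-\lambda/4}}2=\frac12-\frac\lambda8+O(\lambda^2),\qquad\beta(\lambda):=\frac{e^{-\lambda/2}}{24}+\frac{e^{\lambda/2}}8=\frac16+\frac\lambda{24}+\frac{\lambda^2}{48}+O(\lambda^3).$$
Fix a real number $t$, and take $\lambda:=t\sqrt{24}/R$. By Lemma \ref{Saddle}, the expected value is
$$\exp\Bigl(\lambda\Bigl(\frac{R^2}{24}-\frac R8\Bigr)+\frac{t^2}2+o(1)\Bigr).$$
So the moment generating function of $(X-R^2/24+R/8)\sqrt{24}/R$ converges pointwise to $e^{t^2/2}$, and this variable is asymptotically standard normal. For both values of $k$ we have $R^2/24=\sqrt{n/12}+o(1)$ and $R/8=(3n)^{1/4}/4+o(1)$. The theorem follows.
\end{proof}

\end{document}
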